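\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\rr}{\mathcal R}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{A finite complete rewriting system for the R. Thompson group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Thompson's group $F$ is presented, as a monoid, by a finite complete rewriting system. The system has $8$ letters and $34$ rules, and its left-hand sides have length at most $3$. The construction works for every Higman--Thompson group $F_n$. Consequently, Jones' subgroups $\overrightarrow F_n$ and Jones' $3$-colorable subgroup of $F$ have finite complete rewriting systems as well.
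\end{abstract}

\section{Introduction}

For $n\ge 2$, the Higman--Thompson group $F_n$ consists of the increasing piecewise-linear homeomorphisms of $[0,1]$ whose slopes are powers of $n$ and whose finitely many breakpoints lie in $\Z[\frac1n]$. The group $F_2$ is R. Thompson's group $F$. We refer to \cite{CFP,Br87} for background.

A finite complete rewriting system for a group is a finite list of substitutions which, applied in any order and at any places, bring every word to a normal form depending only on the group element. Whether $F$ has such a system is a long-standing question, which as far as we know has remained open. The usual obstruction does not apply: a group with a finite complete rewriting system is of type $F_\infty$ (see \cite{Br92}), and so is $F$ \cite{BG}. There are several partial results in the positive direction. Guba and Sapir \cite{GuSaN} found a complete system over the two standard generators of $F$ and their inverses. Its normal forms make up a regular language, but it has infinitely many rules. Cleary, Hermiller, Stein and Taback \cite{CHST} constructed a tame combing of $F$. The closest result known to us is due to Corwin, Golan, Hermiller, Johnson and \v{S}uni\'c \cite{CGHJS}, who proved that $F$ is autostackable. In an autostackable structure the substitutions have bounded length, but a finite automaton reads the whole preceding part of the word to decide whether a substitution is allowed. This is strictly weaker than having a finite complete system, since there are autostackable groups which are not of type $FP_3$ \cite{BHJ}.

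Our main result answers the question.

\begin{theorem}\label{mainF}
Thompson's group $F$ has a finite complete rewriting system with $8$ letters and $34$ rules.
\end{theorem}

The rules are listed in Section \ref{sec:exa}. Theorem \ref{mainF} is the case $n=2$ of the following.

\begin{theorem}\label{main}
For every $n\ge2$, the group $F_n$ has a finite complete rewriting system with $6n-4$ letters in which every left-hand side has length $2$ or $3$.
\end{theorem}

Our construction resembles the method by which Golan-Polak and Sapir \cite[Sections 4 and 5]{GS} proved that finitely generated closed subgroups of $F$ are undistorted. That method, which builds on \cite[Section 9]{GuSa}, has two parts. The cells of a diagram are listed from right to left. Each cell is then written as a conjugate of a cell with a short context, the conjugator being a derivation which collapses the original context. Consecutive conjugators almost cancel, and the resulting word over a finite alphabet records the walk of a pointer through the diagram.

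Our rules sort the cells into this order. To do so, they have to express cells lying far to the right of the pointer. If such a cell is reached by moving the pointer, one gets the infinite families of rules in \cite{GuSaN}. Instead, we leave the pointer in place and apply a collapsing derivation only to the part of the context between the pointer and the cell. Two cells which are out of order are then detected by a subword of length $2$. The price is that sorting creates auxiliary cells, which have to be sorted in their turn. The main point of the proof is that this process stops. We show this by attaching to each word a string of real numbers which decreases in a wreath order. This is an instance of the technique of semantic labelling \cite{Za}.

\vskip .2cm
\textbf{Organization:} Section \ref{sec:pre} contains the background on rewriting systems and on the groups $F_n$. The rules are defined in Section \ref{sec:sys}. In Section \ref{sec:irr} we show that different irreducible words represent different elements. In Section \ref{sec:term} we prove termination and deduce Theorem \ref{main}. Section \ref{sec:exa} treats $F$ and some of its closed subgroups, and Section \ref{sec:open} lists open problems.

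\section{Preliminaries}\label{sec:pre}

\subsection{Rewriting systems}

A \emph{rewriting system} over an alphabet $A$ is a set of rules $\ell\to r$, where $\ell$ and $r$ are words over $A$. Applying a rule means replacing a word $w_1\ell w_2$ by $w_1rw_2$. A word is \emph{irreducible} if no rule applies to it. The system is \emph{terminating} if there is no infinite sequence of applications of rules. It is \emph{complete} if, in addition, only one irreducible word can be reached from any given word. It is a system \emph{for} a group $G$ if the monoid presented by $A$ and the relations $\ell=r$ is isomorphic to $G$. We write $\equiv$ for equality of words and $1$ for the empty word.

\begin{lemma}\label{criterion}
Let $A$ generate a group $G$ as a monoid, and let $\rr$ be a terminating system over $A$ whose rules hold in $G$. If different irreducible words represent different elements of $G$, then $\rr$ is a complete system for $G$.
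\end{lemma}

\begin{proof}
Every word can be rewritten to an irreducible word, which is determined by its value in $G$. Thus $\rr$ is complete, and two words which are equal in $G$ are equal in the monoid presented by $\rr$.
\end{proof}

\subsection{The wreath order}

Let $D$ be a totally ordered set of symbols. The \emph{wreath order} on finite strings over $D$ is defined by induction on the number of different symbols involved (see \cite[Section 2.1]{Sims}). Given different strings $u$ and $v$, let $a$ be the largest symbol in $uv$ and write
$$u\equiv u_0au_1\cdots au_p,\qquad v\equiv v_0av_1\cdots av_q,$$
where the blocks $u_i,v_i$ do not contain $a$. Then $u\succ v$ if $p>q$, or if $p=q$ and $u_i\succ v_i$ for the first $i$ with $u_i\not\equiv v_i$.

\begin{lemma}\label{wreath}
The wreath order is a total order with the following properties.
\begin{enumerate}
\item[(1)] If $D$ is finite, it is a well-order.
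\item[(2)] If $u\succ v$, then $w_1uw_2\succ w_1vw_2$ for all strings $w_1,w_2$.
\item[(3)] If some symbol of $u$ is larger than every symbol of $v$, then $u\succ v$.
\item[(4)] If $v$ is obtained from $u$ by deleting one or more symbols, then $u\succ v$.
\item[(5)] If $u\succ u'$ and $a$ is larger than every symbol of $u$, $u'$ and $v$, then $ua\succ u'av$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $D$ is finite and argue by induction on $|D|$, cutting all strings into blocks at the largest symbol of $D$. Strings are compared first by the number of blocks and then lexicographically. By induction this gives a well-order. For (2), it suffices to attach one symbol at the same end of $u$ and $v$. This either adds an empty block to both strings, or adds the same symbol to the end block of both. In either case the comparison is unchanged, in the second case by induction. Parts (3) and (5) are immediate from the definition. Part (4) follows from (2) and the case of (3) in which $v$ is empty.
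\end{proof}

\subsection{The groups $F_n$ on the line}

Fix $n\ge2$ and put $N=n-1$. Maps are composed from right to left: $gh(t)=g(h(t))$. Define homeomorphisms $R$ and $y_j$, $j\in\Z$, of the real line by
$$R(t)=t+N,\qquad
y_j(t)=\begin{cases}
t & \text{if } t\le j-1,\\
j-1+n(t-j+1) & \text{if } j-1\le t\le j,\\
t+N & \text{if } t\ge j.
\end{cases}$$

\begin{lemma}\label{conj}
Let $j,d\in\Z$ and let $x$ be an increasing homeomorphism of $\RR$ such that $x(t)=t+d$ for all $t\ge j-1$. Then $xy_j=y_{j+d}x$.
\end{lemma}

\begin{proof}
Both sides take $t$ to $x(t)$ if $t\le j-1$, and to $y_j(t)+d$ if $t\ge j-1$.
\end{proof}

In particular,
\begin{equation}\label{rel}
Ry_j=y_{j+N}R\quad\text{for all }j,\qquad y_iy_j=y_{j+N}y_i\quad\text{for }i<j.
\end{equation}
We use two standard facts \cite{Br87}: the group $F_n$ has the presentation
$$\langle x_0,x_1,\ldots\mid x_i^{-1}x_jx_i=x_{j+N}\text{ for }i<j\rangle,$$
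and all its proper quotients are abelian. By \eqref{rel}, the assignment $x_0\mapsto R^{-1}$, $x_j\mapsto y_j^{-1}$ ($j\ge1$) defines a homomorphism from $F_n$ onto the group generated by $R$ and all the $y_j$. That group is not abelian, so the homomorphism is an isomorphism. From now on we identify the two groups.

As in \cite{BB}, an element of $F_n$ can be pictured as a row of trees. For an interval $I$, let $\iota_I$ be the increasing affine map from $[0,1]$ onto $I$. The \emph{children} of a map $X\colon[0,1]\to\RR$ are the maps $X\iota_{[s/n,(s+1)/n]}$, $s=0,\ldots,N$, in this order. The \emph{pieces} of an element $h\in F_n$ are the maps $h\iota_I$, where
$$I=[an^{-m},(a+1)n^{-m}],\qquad a\in\Z,\ m\ge0.$$
Since $h$ is injective, a piece of $h$ determines $I$. We call the piece \emph{leading} if $m\ge1$ and $n$ divides $a$. Thus all children of a piece of $h$ are pieces of $h$, and only the first child is leading.

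For $g\in F_n$ and $i\in\Z$, put $X_i(g)=g\iota_{[i-1,i]}$. Directly from the definitions,
\begin{equation}\label{merge}
\begin{gathered}
X_i(gy_k)=X_{i+N}(g)\quad\text{for } i>k,\\
\text{the children of }X_k(gy_k)\text{ are }X_k(g),\ldots,X_{k+N}(g).
\end{gathered}
\end{equation}
So multiplication on the right by $y_k$ merges $n$ neighboring entries of the row $(X_i(g))_{i\in\Z}$, and multiplication by $y_k^{-1}$ splits one entry. In the language of diagrams, each attaches one cell. Multiplication by $R$ only shifts the numbering. We think of it as moving a pointer $N$ entries to the right.

\subsection{Sweeps}

The next definition expresses the right-to-left enumeration of the cells of a reduced diagram.

\begin{df}
A \emph{sweep} is a freely reduced word $y_{k_1}^{\eps_1}\cdots y_{k_m}^{\eps_m}$, with $m\ge0$ and $\eps_s=\pm1$, such that for every $s<m$
$$k_{s+1}\le k_s\ \text{ if }\eps_s=1,\qquad k_{s+1}\le k_s+N\ \text{ if }\eps_s=-1.$$
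\end{df}

Up to notation, these are the normal forms of Guba and Sapir \cite{GuSaN}. We include a proof of their uniqueness, because we need to recognize the first letter. For $g,h\in F_n$, call an integer $i$ \emph{active for $(g,h)$} if $X_i(g)$ either is a leading piece of $h$ or is not a piece of $h$.

\begin{lemma}\label{active}
Let $\sigma$ be a sweep, let $g\in F_n$ and put $h=g\sigma$. If $\sigma$ is empty, no integer is active for $(g,h)$. If $\sigma$ begins with $y_k^\eps$, then $k$ is the largest active integer, and $X_k(g)$ is a piece of $h$ if and only if $\eps=1$.
\end{lemma}

\begin{proof}
The first assertion is clear. For the second, write $\sigma\equiv y_k^\eps\sigma'$ and $g'=gy_k^\eps$. By induction, the lemma holds for $\sigma'$ and $(g',h)$.

Suppose that $\eps=1$. No integer greater than $k$ is active for $(g',h)$. Hence, by \eqref{merge}, no integer greater than $k+N$ is active for $(g,h)$. Since $\sigma'$ does not begin with $y_k^{-1}$, the map $X_k(g')$ is a piece of $h$. Its children are $X_k(g),\ldots,X_{k+N}(g)$. So $X_k(g)$ is a leading piece of $h$, and $k+1,\ldots,k+N$ are not active for $(g,h)$.

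Suppose that $\eps=-1$. No integer greater than $k+N$ is active for $(g',h)$, so no integer greater than $k$ is active for $(g,h)$. Assume that $X_k(g)$ is a piece of $h$. Its children are $X_k(g'),\ldots,X_{k+N}(g')$. Hence $k$ is the largest active integer for $(g',h)$, and $X_k(g')$ is a piece of $h$. Then $\sigma'$ begins with $y_k$, which is impossible since $\sigma$ is freely reduced.
\end{proof}

\begin{cy}\label{sweeps}
Different sweeps represent different elements of $F_n$.
\end{cy}

\begin{proof}
By Lemma \ref{active} with $g=1$, the value of a sweep determines whether it is empty and, if it is not, its first letter. Cancel that letter and use induction.
\end{proof}

\section{The rewriting system}\label{sec:sys}

For $j\in\Z$, write
$$j=c(j)N+\bar\jmath,\qquad c(j)=\lceil j/N\rceil,\qquad -N<\bar\jmath\le0.$$

\begin{df}
The alphabet $A_n$ consists of the letters
$$R,\qquad L=R^{-1},\qquad P=y_N,\qquad Q=y_N^{-1}$$
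and, for every $j$ with $-N<j\le 2N$ and $j\ne N$, the letters
$$M_j=y_jR^{c(j)},\qquad S_j=y_j^{-1}R^{c(j)+1}.$$
The letters other than $R$ and $L$ are called \emph{cell letters}. Each cell letter has the form $y_j^\eps R^e$. We call $j$ its \emph{index}, $\eps$ its \emph{sign} and $e$ its \emph{tail}.
\end{df}

There are $6N+2=6n-4$ letters, and they generate $F_n$ as a monoid. Note that $M_j=R^{c(j)}M_{\bar\jmath}$ and $S_j=R^{c(j)}S_{\bar\jmath}$. Thus these letters carry the pointer to the cell which they attach, while $P$ and $Q$ leave it in place.

For $k>-N$ we define words $B_k^+$ and $B_k^-$ over $A_n$:
\begin{align*}
B_k^+&\equiv M_kL^{c(k)}, & B_k^-&\equiv S_kL^{c(k)+1} &&\text{if } -N<k\le2N,\ k\ne N;\\
B_N^+&\equiv P, & B_N^-&\equiv Q;\\
B_k^+&\equiv PB_{k-N}^+Q, & B_k^-&\equiv PB_{k-N}^-Q &&\text{if } k>2N.
\end{align*}
Identifying the signs $\pm$ with $\pm1$, we see from \eqref{rel} that $B_k^\eps$ represents $y_k^\eps$. For $k>2N$, the power of $P$ at the beginning of $B_k^\eps$ is the collapsing derivation mentioned in the introduction.

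To every letter $x\notin\{P,Q\}$ we assign two integers $\theta(x)$ and $d(x)$:
$$\begin{array}{c|cccc}
x & R & L & M_i & S_i\\ \hline
\theta(x) & -N & 0 & \bar\imath & \bar\imath\\
d(x) & N & -N & (c(i)+1)N & c(i)N
\end{array}$$
In all cases $\theta(x)\le0$ and
\begin{equation}\label{transl}
x(t)=t+d(x)\qquad\text{for } t\ge\theta(x).
\end{equation}

\begin{df}
The system $\rr_n$ over $A_n$ has rules of two kinds.
\begin{enumerate}
\item[(1)] The \emph{cancellation rules} are
$$RL\to1,\qquad LR\to1,\qquad PQ\to1,\qquad QP\to1$$
and, for all $i$ with $-N<i\le2N$ and $i\ne N$,
$$M_iS_{\bar\imath}\to R^{c(i)+1},\qquad S_iLM_{\bar\imath}\to R^{c(i)}.$$
\item[(2)] The \emph{exchange rules} are
$$xz\to B^\eps_{j+d(x)}\,x\,R^e,$$
where $x\notin\{P,Q\}$ is a letter and $z$ is a cell letter of index $j>\theta(x)$, sign $\eps$ and tail $e$.
\end{enumerate}
\end{df}

In an exchange rule we have $j+d(x)>-N$, so the right-hand side is defined. The system $\rr_n$ is clearly finite.

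\begin{lemma}\label{valid}
The rules of $\rr_n$ hold in $F_n$.
\end{lemma}

\begin{proof}
The cancellation rules follow from $M_{\bar\imath}=y_{\bar\imath}$ and $S_{\bar\imath}=y_{\bar\imath}^{-1}R$. In an exchange rule $j-1\ge\theta(x)$. Hence \eqref{transl} and Lemma \ref{conj} give $xz=xy_j^\eps R^e=y^\eps_{j+d(x)}xR^e$.
\end{proof}

\section{Irreducible words}\label{sec:irr}

In an irreducible word, a cell letter of positive index can directly follow only $P$ or $Q$. In particular, every irreducible word has the form $P^au$, where $a\in\Z$, the word $u$ does not contain $P$ or $Q$, and a negative power of $P$ stands for a power of $Q$.

\begin{lemma}\label{tosweep}
Let $u$ be an irreducible word which does not contain $P$ or $Q$. Then $u=\sigma R^b$ in $F_n$, for a sweep $\sigma$ and an integer $b$ which together determine $u$. If $\sigma$ begins with $y_k^{\pm1}$, then $k\le2N$ and $k\ne N$.
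\end{lemma}

\begin{proof}
In $u$, the letter $R$ can be followed only by $R$, and it cannot follow $L$. Hence
$$u\equiv L^{l_1}z_1L^{l_2}z_2\cdots L^{l_m}z_mv,$$
where $m\ge0$, all $l_s\ge0$, the word $v$ is a power of $L$ or of $R$, and $z_s$ is a cell letter of index $j_s$ and sign $\eps_s$. Moreover, $j_s\le0$ unless $s=1$ and $l_1=0$.

Using \eqref{rel}, move all powers of $R$ to the right. We get $u=\sigma R^b$ with $\sigma\equiv y_{k_1}^{\eps_1}\cdots y_{k_m}^{\eps_m}$, where
\begin{equation}\label{ks}
k_1=j_1-l_1N,\qquad k_{s+1}-k_s=(j_{s+1}-\bar\jmath_s)+(\delta_s-l_{s+1})N.
\end{equation}
Here $\delta_s=0$ if $\eps_s=1$, and $\delta_s=1$ if $\eps_s=-1$. The assertion about the first index follows at once.

We have $|j_{s+1}-\bar\jmath_s|<N$. If $l_{s+1}=0$, then also $j_{s+1}\le\bar\jmath_s$, because no exchange rule applies to $z_sz_{s+1}$. Thus $k_{s+1}\le k_s+\delta_sN$ in all cases. If $k_{s+1}=k_s$, then $j_{s+1}=\bar\jmath_s$ and $l_{s+1}=\delta_s$. In that case $\eps_{s+1}=\eps_s$, since otherwise $z_sL^{l_{s+1}}z_{s+1}$ would be the left-hand side of a cancellation rule. Hence $\sigma$ is a sweep.

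It remains to recover $u$. We have $j_s=\bar k_s$, except that $j_1=k_1$ when $k_1>0$. Thus $\sigma$ determines the letters $z_s$. The numbers $l_s$ are then given by \eqref{ks}, and $v$ is determined by $b$.
\end{proof}

\begin{lemma}\label{unique}
Different irreducible words represent different elements of $F_n$.
\end{lemma}

\begin{proof}
Suppose that two irreducible words are equal in $F_n$. After cancelling a power of $P$ and possibly exchanging the words, we get an equality $P^au=u'$, where $a\ge0$ and $u,u'$ are irreducible words without $P$ and $Q$. Write $u=\sigma R^b$ and $u'=\sigma'R^{b'}$ as in Lemma \ref{tosweep}. Every $y_j$ is the identity near $-\infty$, so $b=b'$. Put $h=P^a\sigma=\sigma'$.

Assume that $a>0$. If $\sigma$ is empty or its first index is less than $N$, then $y_N^a\sigma$ is a sweep. By Corollary \ref{sweeps}, $\sigma'$ begins with $y_N$, contrary to Lemma \ref{tosweep}. Otherwise the first index $k$ of $\sigma$ is greater than $N$. By Lemma \ref{active}, $k$ is active for $(P^a,h)$. By \eqref{merge} we have $X_k(P^a)=X_{k+aN}(1)$, so $k+aN$ is active for $(1,h)$. Hence $\sigma'$ is non-empty and its first index is at least $k+aN>2N$. This again contradicts Lemma \ref{tosweep}.

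Thus $a=0$. Then $\sigma\equiv\sigma'$ by Corollary \ref{sweeps}, and $u\equiv u'$ by Lemma \ref{tosweep}.
\end{proof}

\section{Termination}\label{sec:term}

We assign to each word over $A_n$ a string over the ordered set $\RR\cup\{*\}$, where the symbol $*$ is smaller than every real number. Roughly speaking, the string lists the points passed on the way to each cell. We will see that an exchange rule deletes a symbol in front of the cell being moved, while everything it creates behind that cell is smaller than the symbol of the cell.

For $j>-N$, define the increasing sequences
$$\Lambda_j^+=(0,N,\ldots,c(j)N),\qquad \Lambda_j^-=(0,N,\ldots,(c(j)-1)N,\,j).$$
Each has $c(j)+1$ terms, and its last term is at least $j$. For $j\le0$ they are $(0)$ and $(j)$. For $g\in F_n$, we denote by $g(\Lambda)$ the string obtained by applying $g$ to each term of a sequence $\Lambda$.

\begin{df}\label{code}
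Let $w$ be a word over $A_n$. Consider an occurrence of a letter in $w$, and let $g\in F_n$ be the value of the prefix which precedes it. The \emph{contribution} of this occurrence is
\begin{enumerate}
\item[(1)] $*$, if the letter is $L$;
\item[(2)] $*\,g(0)$, if the letter is $R$;
\item[(3)] $*\,g(\Lambda_j^\eps)$, if it is a cell letter of index $j$ and sign $\eps$.
\end{enumerate}
There is one exception. If a cell letter of positive index directly follows $P$ or $Q$, then the first two symbols $*\,g(0)$ are left out, and we say that the contribution is \emph{shortened}. The \emph{code} $C(w)$ is the concatenation of the contributions of all letters of $w$.
\end{df}

Shortening never removes the last symbol of a contribution. Its purpose is to make the beginning of $B_k^\eps$ look like a single cell letter of index $k$, however large $k$ is.

\begin{lemma}\label{codeB}
Suppose that $B_k^\eps$ occurs in a word after a prefix with value $g$. Then its letters contribute a string
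$$*\,g(\Lambda_k^\eps)\,v,$$
where all symbols of $v$ are smaller than $g(k)$, except that the first two symbols are left out if $k>0$ and the prefix ends with $P$ or $Q$.
\end{lemma}

\begin{proof}
For $k\le2N$ this is immediate, and $v$ consists of stars. Let $k=k_0+aN$, where $N<k_0\le2N$ and $a\ge1$. Then $B_k^\eps\equiv P^azL^lQ^a$, where $z$ is a cell letter of index $k_0$ and sign $\eps$. Note that $P^m(t)=t+mN$ for $t\ge N$ and $m\ge0$.

The first $P$ contributes $*\,g(0)\,g(N)$, or just $g(N)$ in the exceptional case. For $2\le m\le a$, the $m$-th letter $P$ contributes $g(mN)$. We have $\Lambda_{k_0}^\eps=(0,N,t_0)$ for some $t_0>N$, so $z$ contributes $g((a+1)N)\,g(t_0+aN)$. Together these give $*\,g(\Lambda_k^\eps)$, with the stated exception.

The letters $L$ contribute stars. The letters $Q$ follow prefixes with values $gy_k^\eps P^m$, $1\le m\le a$. So the real numbers which they contribute have the form $gy_k^\eps(t)$ with $t\le(a+1)N\le k-1$. Since $y_k$ fixes such $t$, these numbers are smaller than $g(k)$.
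\end{proof}

\begin{lemma}\label{decrease}
If $w'$ is obtained from $w$ by applying a rule of $\rr_n$, then $C(w)\succ C(w')$.
\end{lemma}

\begin{proof}
Let $w\equiv w_1\ell w_2$ and $w'\equiv w_1rw_2$, and let $g$ be the value of $w_1$. Denote by $C_\ell$ and $C_r$ the contributions of $\ell$ to $C(w)$ and of $r$ to $C(w')$.

By Lemma \ref{valid}, each letter of $w_1$ or $w_2$ makes the same contribution to both codes, except that the contribution of the first letter of $w_2$ may be shortened in only one of them. It can be shortened in $C(w)$ only if $\ell$ ends with $P$ or $Q$. Put
$$C_r'\equiv\begin{cases}
C_r\,*\,g\ell(0)&\text{if $\ell$ ends with $P$ or $Q$},\\
C_r&\text{otherwise.}
\end{cases}$$
By parts (2) and (4) of Lemma \ref{wreath}, it suffices to prove that $C_\ell\succ C_r'$.

\smallskip
\textbf{Case 1: a cancellation rule.} We apply Lemma \ref{wreath}(3).

If $\ell$ is $RL$ or $LR$, then $C'_r$ is empty and $C_\ell$ is not. If $\ell$ is $PQ$ or $QP$, then $C_\ell$ contains $g(N)$ and $C'_r\equiv *\,g(0)$. If $\ell\equiv M_iS_{\bar\imath}$, then $C_\ell$ contains $gM_i(\bar\imath)=g(i+N)$. The symbols of $C'_r$ are at most $g(c(i)N)$, and $c(i)N<i+N$. If $\ell\equiv S_iLM_{\bar\imath}$, then $C_\ell$ contains $g(i)$. The symbols of $C'_r$, if any, are at most $g((c(i)-1)N)$, and $(c(i)-1)N<i$.

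\smallskip
\textbf{Case 2: an exchange rule.} Here $\ell\equiv xz$ and $r\equiv B_k^\eps xR^e$, where $z$ has index $j>\theta(x)$, sign $\eps$ and tail $e$, and $k=j+d$ with $d=d(x)$. Let $a$ be the last symbol of $g(\Lambda_k^\eps)$, so that $a\ge g(k)$.

We first record what $x$ contributes. Suppose that $x\ne L$. After a prefix with value $h$, the unshortened contribution of $x$ is $*\,h(\Gamma)$, where
$$\Gamma=\begin{cases}
(0,N,\ldots,d-N)&\text{if $x$ is $R$ or $M_i$},\\
(0,N,\ldots,d-N,\,i)&\text{if $x$ is $S_i$}.
\end{cases}$$
The list $0,N,\ldots,d-N$ is empty when $d=0$. Every term of $\Gamma$ is smaller than $k$. Indeed, $d-N<k$ because $j>-N$, and for $x=S_i$ we have $i=\bar\imath+d<j+d$.

\emph{Step 1.} We show that $C_\ell\equiv ua$, where the symbols of $u$ are smaller than $a$, and that $C_r$ begins with $u'a$, where $u'$ is obtained from $u$ by deleting at least one symbol.

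Since $x\notin\{P,Q\}$, the contribution of $z$ is not shortened. All terms of $\Lambda_j^\eps$ are at least $\theta(x)$. Hence, by \eqref{transl}, this contribution is $*\,g(d+\Lambda_j^\eps)$, where $d$ is added to each term. If $x=L$, then $d+\Lambda_j^\eps$ consists of $-N$ followed by $\Lambda_k^\eps$, so
$$C_\ell\equiv *\,*\,g(-N)\,g(\Lambda_k^\eps).$$
If $x\ne L$, then $\Lambda_k^\eps$ consists of $0,N,\ldots,d-N$ followed by $d+\Lambda_j^\eps$, and, up to shortening of the contribution of $x$,
$$C_\ell\equiv *\,g(\Gamma)\,*\,g(d+\Lambda_j^\eps).$$
In both cases the displayed string ends with $a$, and its other symbols are smaller than $a$. Also, $*\,g(\Lambda_k^\eps)$ is obtained from it by deleting the second star and at most one other symbol in front of $a$. By Lemma \ref{codeB}, $C_r$ begins with $*\,g(\Lambda_k^\eps)$, possibly without its first two symbols. If the contribution of $x$ to $C_\ell$ is shortened, then $w_1$ ends with $P$ or $Q$ and $x$ has positive index. Then $0$ is a term of $\Gamma$, so $k>0$, and the same two symbols are left out of $C_r$. This completes Step 1.

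\emph{Step 2.} We show that every symbol of $C_r'$ after the prefix $u'a$ is smaller than $g(k)$.

For the symbols contributed by $B_k^\eps$, this is Lemma \ref{codeB}. Put $g'=gy_k^\eps$, and note that $g'(t)=g(t)$ for $t\le k-1$. The letter $x$ which follows $B_k^\eps$ in $r$ contributes only stars and terms of $g'(\Gamma)$. These are smaller than $g(k)$, as the terms of $\Gamma$ are integers smaller than $k$.

The final letters $R$ contribute stars and the numbers $g'x(bN)=g'(d+bN)$, $0\le b<e$. If $\eps=1$, then $e\le c(j)$. Hence $d+bN\le k-1$ and $g'(d+bN)<g(k)$. If $\eps=-1$, then $e\le c(j)+1$. Hence $d+bN<k+N$ and $g'(d+bN)<g'(k+N)=g(k)$.

Finally, if $z$ is $P$ or $Q$, then $k=d+N$, and the last symbol of $C_r'$ is $gxz(0)=g(d)<g(k)$. This completes Step 2.

Thus $C_\ell\equiv ua$ and $C'_r\equiv u'av$, where $a$ is larger than every symbol of $u$, $u'$ and $v$. By parts (4) and (5) of Lemma \ref{wreath}, $C_\ell\succ C_r'$.
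\end{proof}

The wreath order over $\RR\cup\{*\}$ is not a well-order, so we must also control which numbers appear. For $g\in F_n$ put
$$D_g=\{g(t): t\in\Z,\ t\ge-2N\}.$$
For a word $w$, let $D(w)$ be the union of the sets $D_g$ over the values $g$ of all prefixes of $w$, including $1$ and $w$. Every real number in $C(w)$ belongs to $D(w)$, and $D(w)$ has only finitely many elements below any given bound.

\begin{lemma}\label{points}
If $w'$ is obtained from $w$ by applying a rule of $\rr_n$, then $D(w')\subseteq D(w)$.
\end{lemma}

\begin{proof}
We keep the notation of the preceding proof. Only prefixes of $w'$ ending inside $r$ have to be considered. For all $h\in F_n$ and $i\in\Z$ we have $D_{hR}\subseteq D_h$ and $D_{hy_i}\subseteq D_h$. This settles the cancellation rules, whose right-hand sides are powers of $R$.

For an exchange rule, the prefixes in question have values of the form $gP^m$, $g'P^mR^b$ or $g'xR^b$, with $m,b\ge0$. It therefore suffices to consider the two elements $g'=gy_k^\eps$ and $g'x=gxy_j^\eps$. If $\eps=1$, then $D_{g'}\subseteq D_g$ and $D_{g'x}\subseteq D_{gx}$. If $\eps=-1$, then, as $j,k>-N$, we have $D_{g'}\subseteq D_g\cup E$ and $D_{g'x}\subseteq D_{gx}\cup E$, where $E$ consists of the points
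$$g'(k+s)=g'x(j+s)=gxz(j+s-eN),\qquad 0\le s<N.$$
Since $j-eN\ge\bar\jmath-N>-2N$, we get $E\subseteq D_{gxz}\subseteq D(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $w_0\to w_1\to\cdots$ is an infinite sequence of applications of rules of $\rr_n$. By Lemma \ref{decrease}, $C(w_0)\succ C(w_1)\succ\cdots$. By Lemma \ref{wreath}(3), no symbol in these codes exceeds the largest symbol of $C(w_0)$. By Lemma \ref{points}, all the symbols belong to $D(w_0)\cup\{*\}$. Hence only finitely many symbols occur, which contradicts Lemma \ref{wreath}(1). Thus $\rr_n$ is terminating. By Lemmas \ref{valid}, \ref{unique} and \ref{criterion}, it is a complete rewriting system for $F_n$.
\end{proof}

\section{Examples}\label{sec:exa}

\paragraph{Thompson's group $F$.}
Let $n=2$, and write $M,S,V,U$ for $M_0,S_0,M_2,S_2$. In terms of the standard generators of $F$, the eight letters are
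$$L=x_0,\quad R=x_0^{-1},\quad Q=x_1,\quad P=x_1^{-1},$$
$$M=LPR,\quad S=LQR^2,\quad V=R^2M,\quad U=R^2S.$$
The eight cancellation rules are
$$RL\to1,\quad LR\to1,\quad PQ\to1,\quad QP\to1,$$
$$MS\to R,\quad VS\to R^3,\quad SLM\to1,\quad ULM\to R^2.$$
The exchange rules are $RM\to PR$, $RS\to QR^2$ and the $24$ rules in the following table. The entry in row $x$ and column $z$ is the right-hand side of the rule for $xz$.
$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|llll}
 & P & Q & V & U\\ \hline
L & ML & SL^2 & PLR^2 & QLR^3\\
S & PS & QS & VL^2SR^2 & UL^3SR^3\\
R & VL^2R & UL^3R & PVL^2QR^3 & PUL^3QR^4\\
M & VL^2M & UL^3M & PVL^2QMR^2 & PUL^3QMR^3\\
U & PVL^2QU & PUL^3QU & P^2VL^2Q^2UR^2 & P^2UL^3Q^2UR^3\\
V & P^2VL^2Q^2V & P^2UL^3Q^2V & P^3VL^2Q^3VR^2 & P^3UL^3Q^3VR^3
\end{array}$$
There are $34$ rules in all, which proves Theorem \ref{mainF}.

To illustrate Lemma \ref{decrease}, consider the rule for $RV$. The two codes are
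$$C(RV)\equiv{*}\,0\,{*}\,1\,2\,\mathbf 3,\qquad
C(PVL^2QR^3)\equiv{*}\,0\,1\,2\,\mathbf 3\,{*}\,{*}\,{*}\,0\,2\,{*}\,0\,{*}\,1\,{*}\,2.$$
A star has disappeared in front of the largest symbol, and only smaller symbols have appeared behind it.

\paragraph{Closed subgroups of $F$.}
Several of the closed subgroups discussed in \cite{GS} are Higman--Thompson groups. Jones' subgroup $\overrightarrow F_n$ is isomorphic to $F_{n+1}$ \cite{GSJ}, and Jones' $3$-colorable subgroup $\mathcal F$ is isomorphic to $F_4$ \cite{Ren}. Theorem \ref{main} therefore gives the following.

\begin{cy}
The groups $\overrightarrow F_n$, $n\ge2$, and $\mathcal F$ have finite complete rewriting systems.
\end{cy}

The same holds for the maximal subgroups of $F$ which are identified with Higman--Thompson groups in \cite{G1}.

\section{Open problems}\label{sec:open}

Golan \cite{G2} proved that a finitely presented closed subgroup of $F$ with finitely many orbits on the dyadic fractions is of type $F_\infty$. It is natural to ask whether our result extends to these groups.

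\begin{prob}
Does every finitely presented closed subgroup of $F$ have a finite complete rewriting system?
\end{prob}

The proof of Lemma \ref{decrease} uses the invariant order on the line, so it does not apply to groups acting on the circle or on the Cantor set.

\begin{prob}
Do Thompson's groups $T$ and $V$ have finite complete rewriting systems?
\end{prob}

Finally, our termination argument gives no useful bound on the lengths of derivations.

\begin{prob}
Does $F$ have a finite complete rewriting system in which the length of every derivation is bounded by a polynomial in the length of the initial word?
\end{prob}

\begin{thebibliography}{99}

\bibitem{BB} J. Belk and K. S. Brown, \emph{Forest diagrams for elements of Thompson's group $F$}, Internat. J. Algebra Comput. 15 (2005).

\bibitem{BHJ} M. Brittenham, S. Hermiller and A. Johnson, \emph{Homology and closure properties of autostackable groups}, J. Algebra 452 (2016).

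\bibitem{Br87} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987).

\bibitem{Br92} K. S. Brown, \emph{The geometry of rewriting systems: a proof of the Anick--Groves--Squier theorem}, in: Algorithms and Classification in Combinatorial Group Theory, Springer, 1992.

\bibitem{BG} K. S. Brown and R. Geoghegan, \emph{An infinite-dimensional torsion-free $FP_\infty$ group}, Invent. Math. 77 (1984).

\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).

\bibitem{CHST} S. Cleary, S. Hermiller, M. Stein and J. Taback, \emph{Tame combing and almost convexity conditions}, Math. Z. 269 (2011).

\bibitem{CGHJS} N. Corwin, G. Golan, S. Hermiller, A. Johnson and Z. \v{S}uni\'c, \emph{Autostackability of Thompson's group $F$}, J. Algebra 545 (2020).

\bibitem{G1} G. Golan, \emph{Higman--Thompson groups $F_n$ all the way down}, arXiv:2607.04038.

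\bibitem{G2} G. Golan, \emph{Finiteness properties of closed subgroups of Thompson's group $F$}, arXiv:2609.14702.

\bibitem{GSJ} G. Golan and M. Sapir, \emph{On Jones' subgroup of R. Thompson group $F$}, J. Algebra 470 (2017).

\bibitem{GS} G. Golan-Polak and M. Sapir, \emph{On closed subgroups of the R. Thompson group $F$}, arXiv:2105.00531.

\bibitem{GuSa} V. Guba and M. Sapir, \emph{Diagram groups}, Mem. Amer. Math. Soc. 130 (1997), no. 620.

\bibitem{GuSaN} V. Guba and M. Sapir, \emph{The Dehn function and a regular set of normal forms for R. Thompson's group $F$}, J. Austral. Math. Soc. Ser. A 62 (1997).

\bibitem{Ren} Y. Ren, \emph{From skein theory to presentations for Thompson group}, J. Algebra 498 (2018).

\bibitem{Sims} C. C. Sims, \emph{Computation with Finitely Presented Groups}, Cambridge University Press, 1994.

\bibitem{Za} H. Zantema, \emph{Termination of term rewriting by semantic labelling}, Fund. Inform. 24 (1995).

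\end{thebibliography}

\end{document}
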